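\documentclass{article}
\usepackage{amsmath,amssymb}

\def\Q{{\bf Q}}
\def\Z{{\bf Z}}
\def\F{{\bf F}}
\def\A{{\bf A}}
\def\bS{{\bf S}}
\def\SL{{\rm SL}}
\def\GL{{\rm GL}}
\def\Gal{{\rm Gal}}
\def\Br{{\rm Br}}
\def\Nm{{\rm Nm}}
\def\disc{\mathop{\rm disc}\nolimits}
\def\tr{\mathop{\rm tr}\nolimits}
\def\U{{\cal U}}
\def\eps{\varepsilon}
\def\ra{\rightarrow}
\def\ms{\mapsto}
\newcommand{\stmt}[2]{\par\medskip{\sc #1.-} {\it #2}\par\medskip}

\begin{document}
\begin{center}
{\large\bf Families of polynomials ramified in order $3$, descent along alternating groups and the Grunwald problem for their extensions}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\medskip

\section{Introduction}

We place the general polynomial of degree $n$ in a family, parametrised by an affine space, which is ramified only in order $3$ and which degenerates at infinity to a quadratic extension of an algebra of degree $[n/2]$. From this we obtain a descent theorem for rational points along torsors under symmetric and alternating groups. We then solve the Grunwald problem, up to the Brauer--Manin obstruction, for a class of non-solvable groups which contains all extensions, split or not, of $A_n$ or $S_n$ by a solvable group of order prime to $3$.

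All fields have characteristic $0$.

\stmt{Definition}{A torsor under a finite group scheme, or an \'etale algebra, over a field $\kappa((\pi))$ is {\rm ternary} if inertia acts on it through a group of order $1$ or $3$. A covering of a dense open subset of an affine space is {\rm ternary} if it is so along every prime divisor of that affine space.}

{\sc Example.-} Let $n$ be odd and let $P=\prod(x-x_i)$ be general. The skew-symmetric matrix $(1/(x_i-x_j))$ has a kernel vector $(c_i)$. If $Q/P=\sum c_i^2/(x-x_i)$, the derivative of $Q/P$ is $-(\sum c_i/(x-x_i))^2$, and the roots of $P-tQ$ define a ternary covering of the $t$-line. This is Mestre's pencil $[14]$.

\medskip

Our model is the article $[15]$. There Mestre finds a canonical pencil, with a single type of ramification, through the general polynomial with group ${\rm L}_3(2)$. The member at infinity has a smaller group, and this reduces Noether's problem for ${\rm L}_3(2)$ to the case of $S_4$. (Plans $[16]$ uses the pencil of the example in the same way.) We apply this reduction to weak approximation instead of rationality. The type of ramification then becomes the decisive point, and the pencil has to be replaced by a family of higher dimension.

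Write $n=2m+\eps$ with $m\geq 1$ and $\eps\in\{0,1\}$. Let $I$ be the set $\{\pm1,\ldots,\pm m\}$, to which we add $0$ if $n$ is odd. Take variables $y_1,\ldots,y_m$ and $p=(p_{|a|})_{a\in I}$, and put $y_{-j}=-y_j$, $y_0=0$, $u_j=-y_j^2$. Let $M$ be the matrix indexed by $I$ with
$$M_{aa}=p_{|a|},\qquad M_{ab}=\frac1{y_b-y_a}\quad(a\neq b).$$
The polynomial $P_{u,p}(x)=\det(x-M)$ depends only on $u$ and $p$, and is invariant under the group $S_m$ permuting the pairs $(u_j,p_j)$, $1\leq j\leq m$. We call $u$ {\it admissible} if the $u_j$ are non-zero and
$$(u_i-u_j)(u_i+u_j)(u_i^2+14u_iu_j+u_j^2)\neq0\qquad(i\neq j).$$
An element of an \'etale algebra of rank $m$ is admissible if the family of its conjugates is. Let $\U$ be the variety of pairs $(u,p)$ with $u$ admissible and $P_{u,p}$ separable.

\stmt{Theorem 1}{a) The map $(u,p)\ms P_{u,p}$ induces a birational morphism from $\U/S_m$ to the space of monic polynomials of degree $n$.

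b) There is an invertible $S_m$-invariant function $\Delta$ on $\U$, defined over $\Q$, such that $\disc P_{u,p}=\Delta^2u_1\cdots u_m$.

c) For fixed admissible $u$, the roots of $P_{u,p}$ define a ternary covering of the affine space of the $p$.

d) Let $L$ be an \'etale algebra of rank $m$ over a field $K$ and let $u\in L$ be admissible. Put $p_j=u_j/s$ for $j\geq1$, and $p_0=0$. Then $P_{u,p}$ is separable over $K((s))$ and defines the algebra $(L[\sqrt u]\times K^\eps)\otimes_KK((s))$.}

The matrix $M$ is a Calogero--Moser matrix, and a) rests on Wilson's bispectral symmetry $[20]$. Scavia, Tschinkel and Zhang $[18]$ solved Noether's problem for $A_n$ by means of statements analogous to a) and b), for a closely related matrix. What we add is c) and d), which give two applications.

\bigskip
\begin{center}
I. {\sc Descent}
\end{center}

Let $k$ be a number field and $X$ a smooth rationally connected $k$-variety. (By this we mean that $X$ is geometrically integral and that a smooth compactification of $X$ is geometrically rationally connected.) Let $X(k_\Omega)^{\Br}$ be the subset of $\prod_vX(k_v)$ orthogonal to the unramified Brauer group. One says that $X$ has property (BM) if $X(k)$ is dense in $X(k_\Omega)^{\Br}$. Colliot-Th\'el\`ene conjectures that this is always the case.

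Wittenberg's descent conjecture $[21,\ \S3]$ concerns a torsor $Z\ra X$ under a linear group, with $Z$ rationally connected. It predicts that $X$ has (BM) if all the twists $Z_\tau$ of $Z$ have it. It is known for connected groups $[9]$, $[12]$, for finite supersolvable groups $[10]$, and, by recent work of Demeio $[3]$, for finite solvable groups. We prove it for symmetric and alternating groups under one local condition.

A smooth geometrically integral variety over $\kappa((\pi))$ will be called {\it split} if it has a point over $\kappa_1((\pi))$ for some regular extension $\kappa_1$ of $\kappa$.

Let $k'$ be a non-zero \'etale $k$-algebra and $d\in k'^*$. Let $\bS_n$ be the Weil restriction of $S_n$ from $k'$ to $k$. For $n\geq2$, let $\A_n^d$ be the Weil restriction of the twist of $A_n$ in which the Galois group of $k'[\sqrt d]$ acts through conjugation by $(12)$. For $k'=k$ and $d=1$ these are the constant groups $S_n$ and $A_n$.

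\stmt{Theorem 2}{Let $\Gamma$ be $\bS_n$ or $\A_n^d$, acting freely on a smooth quasi-projective rationally connected $k$-variety $Z$. Assume that:

(i) $Z_\tau$ has {\rm (BM)} for every $\Gamma$-torsor $\tau$ over $k$;

(ii) $Z_\tau$ is split for every field $\kappa\supset k$ and every ternary $\Gamma$-torsor $\tau$ over $\kappa((\pi))$.

Then $Z/\Gamma$ has {\rm (BM)}.}

Nothing is required when the inertia has even order, although such inertia is precisely what occurs along the discriminant.

\bigskip
\begin{center}
II. {\sc The Grunwald problem}
\end{center}

Let $G$ be a finite group. The Grunwald problem asks for a Galois extension of $k$ with group $G$ and with prescribed completions at a finite set $S$ of places. Wang showed that it can fail for $\Z/8\Z$. The expected answer is that $\SL_N/G$ has (BM), which implies that the problem is solvable when no finite place of $S$ divides $|G|$; see $[4]$, $[7]$, $[13]$.

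Property (BM) was proved for supersolvable groups by Harpaz and Wittenberg $[9]$ and for solvable groups by Demeio $[3]$. It holds for $A_n$ by $[18]$. It passes from a group to its split extensions by abelian groups $[7]$ and by certain other kernels $[10]$. Boughattas and Neftin $[1]$ showed that it passes to extensions whose kernel is a product of groups $A_5$ and $S_n$, $n\neq2,6$. These results leave open the case of a general non-split extension of an alternating group by a solvable group.

\stmt{Theorem 3}{Let $G$ be a finite group whose composition factors are cyclic or are alternating groups $A_n$ with $n\neq6$. Assume that the last term of the derived series of $G$ has no composition factor of order $3$. Then every homogeneous space of $\SL_N$ over a number field, with geometric stabiliser $G$, has {\rm (BM)}.}

In terms of Galois extensions, this gives:

\stmt{Theorem 3'}{Let $G$ be as in Theorem $3$, or let $G$ be an extension of $A_n$ or $S_n$ (any $n\geq5$) by a solvable group of order prime to $3$. Let $S$ be a finite set of places of a number field $k$, containing no finite place which divides $|G|$. Given continuous homomorphisms $\varphi_v:\Gal_{k_v}\ra G$ for $v\in S$, there is a continuous surjection $\Gal_k\ra G$ whose restriction at each $v\in S$ is conjugate to $\varphi_v$.

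If $G$ is moreover perfect with trivial Schur multiplier, this holds for every finite set $S$.}

{\bf Examples.-}

1) The groups $\GL_4(\Z/2^j\Z)$ and ${\rm Sp}_4(\Z/2^j\Z)$, for all $j$. They are extensions of $A_8$ and of $S_6$ by $2$-groups.

2) For a prime $\ell\neq3$, all the finite quotients of the universal $\ell$-Frattini cover of $A_n$.

3) Let $G_0$ be a perfect extension of $A_n$, $n\geq8$, by a solvable group of order prime to $3$. Its Schur multiplier has the same $3$-part as that of $A_n$, which is trivial. So the last assertion of Theorem 3' applies to the universal central extension of $G_0$.

\medskip

{\sc Remark.-} We do not know how to remove condition (ii) from Theorem 2, or the conditions on the prime $3$ and on $A_6$ from Theorem 3. Section 6 treats some of the excluded groups.

\section{Property (BM)}

Property (BM) is a stable birational invariant of smooth rationally connected varieties. By $[5]$, the total space of a fibration with rationally connected base and generic fibre is rationally connected. Call a scheme over a field {\it good} if it contains a geometrically integral open subscheme. We use the following three results, over a number field $k$.

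\medskip

(A) (Harari $[6]$; see also $[8,\ \S9]$.) Let $W$ be smooth and proper, and let $W\ra{\bf P}^1$ be dominant with rationally connected generic fibre. Assume that the fibres over all closed points of $\A^1$ are good, and that the fibres over all but finitely many rational points have (BM). Then $W$ has (BM).

\medskip

(B) Let $T$ be a torus. Torsors under $T$ over $k$ have (BM), and the closure of $T(k)$ in $\prod_vT(k_v)$ has finite index (see Sansuc $[17]$). The descent conjecture holds for $T$ ($[9$, Cor.\ 2.2$]$; see also $[12]$).

\medskip

(C) (Demeio $[3$, Theorem 1.4$]$.) Let $T\ra Q$ be an epimorphism of tori, with $Q$ quasi-trivial. Let $V\ra Q$ be a smooth $T$-equivariant morphism with rationally connected fibres, and let $(a_v)\in V(k_\Omega)^{\Br}$. Then there are $q\in Q(k)$ and $(b_v)\in V_q(k_\Omega)^{\Br}$ such that $b_v$ is arbitrarily close to $a_v$ at finitely many given finite places, and lies in the connected component of $a_v$ at each infinite place.

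\medskip

The next two lemmas are known consequences. We include the deductions in order to have the exact forms that we need.

\stmt{Lemma 1}{Let $W$ be smooth and let $W\ra\A^\nu$ be dominant with rationally connected generic fibre. Assume that the fibres over the rational points of a dense open subset have {\rm (BM)}. Assume also that the generic fibre is split over the completion of $k(\A^\nu)$ along each prime divisor of $\A^\nu$. Then $W$ has {\rm (BM)}.}

After a birational modification we may suppose $W$ proper over $\A^\nu$. Let $\kappa[[\pi]]$ be the completed local ring of a prime divisor. A $\kappa_1((\pi))$-point of the generic fibre extends to a section of the regular scheme $W\otimes\kappa_1[[\pi]]$, and a section meets the special fibre at a smooth point. As $\kappa$ is algebraically closed in $\kappa_1$, the fibre of $W$ over the generic point of the divisor is good. By spreading out, all fibres are good outside a closed subset of codimension at least $2$.

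We show by induction on $\nu$ that this last property suffices. For $\nu=1$ this is (A). For $\nu>1$, compose with the first coordinate $\A^\nu\ra\A^1$. For general $t\in k$, the fibre $W_t$ is smooth and $W_t\ra\A^{\nu-1}$ satisfies the same hypotheses, so $W_t$ has (BM). For every closed point $t$ of $\A^1$, the hyperplane above $t$ is geometrically integral over $k(t)$ and the fibre over its generic point is good. Hence $W_t$ is good, and (A) applies.

\stmt{Lemma 2}{The descent conjecture holds for torsors $Y\ra X$ of smooth quasi-projective rationally connected varieties under a finite commutative $k$-group $F$.}

This is the commutative case of Demeio's solvable descent, and the argument is that of $[9]$, $[10]$. Choose an exact sequence $1\ra F\ra T\ra Q\ra1$, where $T$ is a torus and $Q$ a quasi-trivial torus $[2$, Prop.\ 1.3$]$. Then $(Y\times T)/F$ is a $T$-torsor over $X$. By (B) it is enough to prove (BM) for each twist $V$ of it. By Hilbert's Theorem 90, $V$ has a $T$-equivariant morphism to $Q$, whose fibres over rational points are twists of $Y$.

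Let $(a_v)\in V(k_\Omega)^{\Br}$, and take $q$ and $(b_v)$ as in (C). At an infinite place, the identity component $T(k_v)^0$ is transitive on each component of $Q(k_v)$. So the component of $b_v$ in $V(k_v)$ is the union of the $T(k_v)^0$-translates of its component in $V_q(k_v)$. Moving $b_v$ in the latter does not change the Brauer pairing, and we may suppose $a_v=t_vb_v$ with $t_v\in T(k_v)^0$.

Approximate $(b_v)$ by a point $b\in V_q(k)$. The closure of $T(k)$ has finite index, so it contains $\prod_{v|\infty}T(k_v)^0$. Choose $t\in T(k)$ close to $t_v$ at the infinite places and close to $1$ at the given finite places. Then $tb$ approximates $(a_v)$.

\section{Proof of Theorem $1$}

Let $(f_a)_{a\in I}$ be the standard basis, $w=\sum f_a$, and $Y={\rm diag}(y_a)$. Let $q$ be the symmetric bilinear form with $q(f_a,f_b)=1$ if $b=-a$, and $0$ otherwise. Its determinant is $(-1)^m$. Direct inspection shows that $M$ is self-adjoint and $Y$ skew-adjoint for $q$, and that
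$$MY-YM+1=q(w,\cdot)\,w.\eqno(1)$$

\stmt{Lemma 3}{Suppose that $M$ has distinct eigenvalues $x_1,\ldots,x_n$. For each $i$ there is a unique eigenvector $e_i$ for $x_i$ with $q(w,e_i)=1$. The $e_i$ form an orthonormal basis, in which $Y$ has zero diagonal and off-diagonal entries $1/(x_i-x_j)$.}

Any eigenvectors $e_1,\ldots,e_n$ are pairwise orthogonal, hence non-isotropic. By (1),
$$(x_i-x_j)\,q(Ye_j,e_i)=q(w,e_i)\,q(w,e_j)-q(e_i,e_j).$$
For $i=j$ this gives $q(w,e_i)^2=q(e_i,e_i)\neq0$, whence the normalisation and $q(e_i,e_i)=1$. For $i\neq j$ it gives the off-diagonal entries. The diagonal vanishes because $Y$ is skew-adjoint.

\medskip

{\it Proof of d).} Let $N$ be the off-diagonal part of $M$ and put $u_0=0$. Then $sM={\rm diag}(u_{|a|})+sN$. The $u_j$ are distinct and non-zero. By Hensel's lemma, $\bar K[[s]]^I$ is a direct sum of $sM$-stable summands which reduce modulo $s$ to the planes $\langle f_j,f_{-j}\rangle$ and, if $n$ is odd, to the line $\langle f_0\rangle$. On the $j$-th summand, $sM$ has matrix
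$$u_j+s\begin{pmatrix}0&-1/(2y_j)\\1/(2y_j)&0\end{pmatrix}+O(s^2).$$
The eigenvalues of $sM$ are therefore series in $\bar K[[s]]$ of the form
$$u_j\pm\frac{s}{2\sqrt{u_j}}+O(s^2),$$
together with one series $O(s)$ if $n$ is odd. They are distinct, and $\Gal_K$ permutes them as it permutes the geometric points of $L[\sqrt u]\times K^\eps$. This proves d). In particular, for every admissible $u$, the polynomial $P_{u,p}$ is separable for general $p$.

\medskip

{\it Proof of a).} By Lemma 3, the polynomial $P_{u,p}$ determines the pair $(M,Y)$ up to conjugation. The eigenvalues of $Y$ give the $u_j$, and $p_{|a|}$ is the trace of the product of $M$ with the spectral projector of $Y$ for $y_a$. So the morphism in a) is injective on geometric points. Both varieties are irreducible of dimension $n$, so it is birational.

\medskip

{\it Proof of b).} Let $K=\Q(u,p)^{S_m}$, and let $g$ be the matrix whose columns are the $e_i$ in the basis $(f_a)$. Then $(\det g)^2=(-1)^m$. An element $\sigma$ of $\Gal_K$ induces a permutation $\sigma_x$ of the $x_i$ and a permutation $\sigma_y$ of the $y_a$, the latter commuting with $a\ms-a$. By the uniqueness in Lemma 3, $\sigma$ permutes the columns of $g$ by $\sigma_x$ and its rows by $\sigma_y$. It also multiplies $y_1\cdots y_m$ by the sign of $\sigma_y$. Hence
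$$\Delta=\frac{\det g}{y_1\cdots y_m}\prod_{i<j}(x_i-x_j)$$
lies in $K$, and $\Delta^2=\disc P_{u,p}/(u_1\cdots u_m)$. The right side is invertible on the smooth variety $\U$, and therefore so is $\Delta$.

\medskip

For c) we work over an algebraically closed field. Let $\nu=m+\eps$ be the number of the variables $p_j$.

\stmt{Proposition 1}{For admissible $u$, the set of $p$ for which $P_{u,p}$ has a root of multiplicity at least $4$ has codimension at least $2$ in $\A^\nu$.}

We may suppose $n\geq4$, so that $\nu\geq2$. Adding a constant to all the $p_j$ translates the roots. It is thus enough to show that the set $\Sigma$ where $x^4$ divides $P_{u,p}$ has dimension less than $\nu-2$.

Suppose not. Then some component of $\Sigma$ projects dominantly onto $\nu-2$ of the coordinates, so its closure in $({\bf P}^1)^\nu$ contains a point $p^*$ with at most two finite coordinates. Divide the row of index $a$ in $x-M$ by $p_{|a|}$ whenever $p^*_{|a|}=\infty$. The determinant obtained is regular near $p^*$. Its value at $p^*$ is, up to sign, the characteristic polynomial of the principal submatrix $M^*$ belonging to the finite coordinates. This polynomial is therefore divisible by $x^4$. It follows that $M^*$ is indexed by $\{\pm i,\pm j\}$ for two distinct $i,j\geq1$, and is nilpotent.

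From $\tr M^*=0$ we get $p_j^*=-p_i^*$. The off-diagonal part of $M^*$ is a skew-symmetric matrix, and one finds
$$\tr M^{*3}=-\frac32\,p_i^*\Big(\frac1{y_i^2}-\frac1{y_j^2}\Big).$$
Hence $p_i^*=p_j^*=0$. But then
\begin{align*}
-\frac12\tr M^{*2}&=\frac1{4y_i^2}+\frac1{4y_j^2}+\frac2{(y_i-y_j)^2}+\frac2{(y_i+y_j)^2}\\
&=-\frac{(u_i+u_j)(u_i^2+14u_iu_j+u_j^2)}{4u_iu_j(u_i-u_j)^2},
\end{align*}
which is not zero. This contradiction proves the proposition.

\medskip

{\it Proof of c).} Let ${\cal O}=\bar\kappa[[\pi]]$ be the completed strict henselisation of $\A^\nu$ along a prime divisor. The matrix $M$ has entries in ${\cal O}$, and $q$ is unimodular on ${\cal O}^I$. By Hensel's lemma, ${\cal O}^I$ is the orthogonal sum of $M$-stable summands, one for each eigenvalue of $M$ modulo $\pi$. Each summand is unimodular, and has rank at most $3$ by Proposition 1.

Fix a summand. The inertia group permutes the vectors $e_i$ belonging to it. These are orthonormal, so the square of their determinant in an ${\cal O}$-basis of the summand is a unit. This determinant therefore lies in ${\cal O}$, and inertia acts by even permutations. An even permutation of at most three letters has order $1$ or $3$. As the inertia acts through a cyclic group, Theorem 1 is proved.

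\medskip

{\sc Remarks.-} 1) For $n=3$ and $p_1=0$, one finds
$$P_{u,p}=x^3-\frac9{4u}\,x-p_0\Big(x^2-\frac1{4u}\Big),\qquad\disc P_{u,p}=\frac1u\Big(p_0^2+\frac{27}{4u}\Big)^2.$$

2) For odd $n$, the vector $f_0$ spans the kernel of $Y$. By Lemma 3, letting $p_0$ alone vary gives the pencil of the example in the introduction.

\section{Proof of Theorem $2$}

We argue by induction on $n$, the case $n=1$ being empty. The group $\bS_n$ and the group $\A_n^d$ will both be reduced to $\bS_m$. We write the proof for $\Gamma=\A_n^d$. For $\bS_n$, delete the coordinates $\delta$ and $\eta$ and the equations in which they occur. For a field $K\supset k$ we put $K'=k'\otimes_kK$, and we apply Theorem 1 to each factor of $K'$.

Let $B$ be the $k$-variety whose $K$-points are the pairs $(P,\delta)$, where $P\in K'[x]$ is monic and separable of degree $n$, $\delta\in K'$, and $\disc P=d\delta^2$. It is the quotient by $\Gamma$ of the open subset $V^\circ$ of the twisted permutation representation where the coordinates are distinct. A point $b=(P,\delta)$ thus defines a $\Gamma$-torsor $\tau(b)$, with underlying algebra $K'[x]/(P)$.

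Put $X_1=(Z\times V^\circ)/\Gamma$. This is an open subset of a vector bundle over $Z/\Gamma$, so it is enough to prove (BM) for $X_1$. The fibre of $X_1\ra B$ at $b$ is $Z_{\tau(b)}$.

Let $C$ be the Weil restriction from $k'$ to $k$ of the variety of triples $(u,p,\eta)$ with $(u,p)\in\U$ and $u_1\cdots u_m=d\eta^2$. It is geometrically rational, and $\bS_m$ acts freely on it. By a) and b) of Theorem 1, the map
$$(u,p,\eta)\ms(P_{u,p},\Delta\eta)$$
induces a birational morphism $C/\bS_m\ra B$. Put
$$Z'=C\times_BX_1.$$
This variety is smooth, quasi-projective and rationally connected. The group $\bS_m$ acts freely on it, and $Z'/\bS_m$ is birational to $X_1$. Since $m<n$, it remains to verify (i) and (ii) for $Z'$.

An $\bS_m$-torsor over $K$ is an \'etale $K'$-algebra $L$ of rank $m$. Let $\Theta_L$ be the $K$-variety of pairs $\theta=(u,\eta)$ with
$$u\in L^*,\qquad\eta\in K'^*,\qquad\Nm_{L/K'}(u)=d\eta^2.$$
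It is a torsor under a torus, and the twist $Z'_L$ maps to it. If $u$ is admissible, let $W_\theta$ be the fibre of $Z'_L$ at $\theta$. It maps to the affine space of the $p\in L\times K'^\eps$. Over the dense open subset where $P_{u,p}$ is separable, its fibres are twists $Z_\tau$, the underlying algebra of $\tau$ being $K'[x]/(P_{u,p})$. In particular $W_\theta$ is smooth and rationally connected.

\stmt{Proposition 2}{Let $K=\kappa((\pi))$ and $\theta=(u,\eta)\in\Theta_L(K)$, with $u$ admissible. If the algebra $L[\sqrt u]$ is ternary, then $W_\theta$ is split.}

Consider the $K((s))$-point $p$ of Theorem 1 d). The corresponding $\Gamma$-torsor is trivialised by a finite extension of $K$. So it comes from a $\Gamma$-torsor $\tau_\infty$ over $K$, whose underlying algebra is $L[\sqrt u]\times K'^\eps$. This torsor is ternary. By (ii), $Z_{\tau_\infty}$ has a point over $K_1=\kappa_1((\pi))$, for some regular extension $\kappa_1/\kappa$.

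Thus $W_\theta$ has a point over $K_1((s))$. Specialising $s$ to $0$, we get a $K_1$-point of a smooth compactification of $W_\theta$. By the implicit function theorem over the complete field $K_1$, the variety $W_\theta$ itself has a $K_1$-point.

\medskip

{\it Condition (ii) for $Z'$.} Let $L$ be ternary over $K=\kappa((\pi))$. Put $\kappa'=k'\otimes_k\kappa$, and let $\lambda\subset L$ be the algebraic closure of $\kappa$ in $L$, that is, the product of the residue fields. The ramification indices of $L$ are odd, so for $u\in\lambda^*$ we have
$$\Nm_{L/K'}(u)\equiv\Nm_{\lambda/\kappa'}(u)\pmod{\kappa'^{*2}}.$$
The equation $\Nm_{\lambda/\kappa'}(u)=d\eta^2$ defines a torsor under a $\kappa$-torus, whose function field is a regular extension of $\kappa$. After replacing $\kappa$ by this field, we therefore have a point $(u,\eta)$ of $\Theta_L(K)$ for which $u$ is a unit. Then $L[\sqrt u]$ is unramified over $L$, and so is ternary.

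Replacing $(u,\eta)$ by $(uz^2,\eta\,\Nm(z))$ for a general $z\in L^*$ makes $u$ admissible without changing $L[\sqrt u]$. By Proposition 2, $W_\theta$ is split. A regular extension of a regular extension is regular, so $Z'_L$ is split.

\medskip

{\it Condition (i) for $Z'$.} Now let $L$ be an \'etale $k'$-algebra of rank $m$.

We first show that $W_\theta$ has (BM) for every $\theta\in\Theta_L(k)$ with $u$ admissible. We apply Lemma 1 to its map to the space of the $p$. The fibres over general rational points have (BM) by (i). Over $\bar k$, the base and the torsor $\tau$ are products of $[k':k]$ factors, to each of which Theorem 1 c) applies. Hence $\tau$ is ternary along every prime divisor, and the generic fibre is split there by (ii).

If $\Theta_L(k)$ is empty, then $\Theta_L(k_\Omega)^{\Br}$ is empty by (B). The same is then true for $Z'_L$, and there is nothing to prove. Otherwise, for $\theta_0=(c,\eta_0)\in\Theta_L(k)$, consider the morphism
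$$\phi_{\theta_0}:\ {\rm Res}_{L/k}{\bf G}_m\ra\Theta_L,\qquad z\ms(cz^2,\ \eta_0\,\Nm_{L/k'}(z)).$$
It is a torsor under a finite commutative subgroup $F$ of ${\rm Res}_{L/k}{\bf G}_m$. By Hilbert's Theorem 90, each of its twists is again of the form $\phi_{\theta_0}$, for some other $\theta_0$. Let $Y_{\theta_0}\ra Z'_L$ be the pull-back of $\phi_{\theta_0}$. The variety $Y_{\theta_0}$ is rationally connected, and by Lemma 2 it is enough to prove that every $Y_{\theta_0}$ has (BM).

We apply Lemma 1 to the map from $Y_{\theta_0}$ to the affine space of the $z\in L$. The fibres over general rational points are varieties $W_\theta$, which have (BM). Let $K$ be the completion of the function field of this affine space along any prime divisor. The generic point $z$ gives an admissible element $u=cz^2$ of $L\otimes_kK$, and
$$(L\otimes_kK)[\sqrt u]=L[\sqrt c]\otimes_kK.$$
This algebra is unramified, since it comes from $k$. By Proposition 2 the generic fibre is split over $K$. So $Y_{\theta_0}$ has (BM), and Theorem 2 follows.

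\section{The Grunwald problem}

Let $X$ be a homogeneous space of $\SL_N$ over a field $K$, with finite geometric stabiliser $G$. Since $\SL_N$ is simply connected, $\pi_1(X)$ is an extension of $\Gal_K$ by $G$, and the action of $\SL_N$ lifts to every finite \'etale covering of $X$. A geometrically connected covering is therefore again a homogeneous space. If the extension splits, then $X(K)\neq\emptyset$: a section defines a covering which is a torsor under $\SL_N$, and $H^1(K,\SL_N)$ is trivial.

The following lemma is what makes condition (ii) hold.

\stmt{Lemma 4}{Let $R$ be a finite group whose composition factors are non-abelian alternating groups or cyclic groups of order different from $3$. Let
$$1\ra R\ra\Pi\ra\mu_3\rtimes\Gal_\kappa\ra1$$
be an extension of profinite groups. There is a regular extension $\kappa_1/\kappa$ such that the map $\mu_3\rtimes\Gal_{\kappa_1}\ra\mu_3\rtimes\Gal_\kappa$ lifts to $\Pi$.}

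We first reduce to the case where $|R|$ is prime to $3$. If $3$ divides $|R|$, then $\Pi$ has a chief factor $R_1/R_2\simeq A_a^b$ inside $R$, with $a\geq5$. Let $H/R_2$ be a Sylow $\ell$-subgroup of it, where $\ell=5$ if $a=5$ and $\ell=2$ otherwise. The normaliser of $H/R_2$ in $R_1/R_2$ is solvable of order prime to $3$. Indeed, a Sylow $5$-subgroup of $A_5$ has a normaliser of order $10$, and the Sylow $2$-subgroups of $A_a$ are self-normalising for $a\geq6$ (see $[11]$). By the Frattini argument, the normaliser of $H$ in $\Pi$ still surjects onto $\mu_3\rtimes\Gal_\kappa$. Its intersection with $R$ is smaller than $R$ and satisfies the same hypothesis. We replace $\Pi$ by this normaliser and repeat.

Now let $|R|$ be prime to $3$. A Sylow $3$-subgroup $J$ of the inverse image of $\mu_3$ maps isomorphically onto $\mu_3$. By the Frattini argument again, its normaliser surjects onto $\mu_3\rtimes\Gal_\kappa$. Let $\Pi_0$ be the inverse image of $\Gal_\kappa$ in this normaliser. It suffices to lift $\Gal_{\kappa_1}\ra\Gal_\kappa$ to $\Pi_0$, for such a lift and $J$ together give the required homomorphism.

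The kernel of $\Pi_0\ra\Gal_\kappa$ is finite. So $\Pi_0$ is the fibre product of $\Gal_\kappa$ and of a finite group $E$ over a common quotient $\Gal(\lambda/\kappa)$. Let $E$ act on $\lambda((t_e)_{e\in E})$, the rational function field in variables $t_e$, through $\Gal(\lambda/\kappa)$ on $\lambda$ and by translation on the variables. The fixed field $\kappa_1$ is regular over $\kappa$, and the resulting homomorphism $\Gal_{\kappa_1}\ra E$ provides the lift.

\stmt{Proposition 3}{Let $X$ be a homogeneous space of $\SL_N$ over $k$ with finite stabiliser, and let $Z\ra X$ be a geometrically connected $\Gamma$-torsor. If the geometric stabiliser $R$ of $Z$ is as in Lemma $4$, then condition (ii) of Theorem $2$ holds.}

We have $\pi_1(X)/R=\Gamma(\bar k)\rtimes\Gal_k$. A torsor $\tau$ over $K=\kappa((\pi))$ gives a homomorphism from $\Gal_K$ to this group, and $\pi_1(Z_\tau)$ is the corresponding pull-back of $\pi_1(X)$. Now $\Gal_K=\hat\Z(1)\rtimes\Gal_\kappa$. If $\tau$ is ternary, the homomorphism factors through $\mu_3\rtimes\Gal_\kappa$. By Lemma 4 it lifts to $\pi_1(X)$ over $\kappa_1((\pi))$, for some regular extension $\kappa_1/\kappa$. So $Z_\tau$ has a point over $\kappa_1((\pi))$.

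\medskip

{\it Proof of Theorem $3$.} We use induction on $|G|$. If $G$ is trivial, then $X\simeq\SL_N$ is rational. We may suppose that $X(k_\Omega)^{\Br}$ is not empty.

Suppose first that $G$ is not perfect. The variety $X_{\bar k}$ has only constant units, and its Picard group is ${\rm Hom}(G,\bar k^*)$. The locally constant classes of $\Br(X)$ are unramified, so they give no obstruction, and $X$ admits a universal torsor $Y\ra X$ (see $[19,\ \S6.1]$). This is a torsor under a finite commutative group, and it becomes $\SL_N/[G,G]\ra\SL_N/G$ over $\bar k$. Its twists are homogeneous spaces with geometric stabiliser $[G,G]$. This group satisfies the hypothesis of the theorem, so the twists have (BM). Lemma 2 gives (BM) for $X$.

Suppose now that $G$ is perfect and non-trivial. Then $G$ has no composition factor of order $3$, and it has a quotient $A_n$ with $n\geq5$, $n\neq6$. Let $R$ be the intersection of the kernels of all surjections $G\ra A_n$. It is characteristic in $G$, and $G/R\simeq A_n^r$ for some $r\geq1$. Conjugation gives a homomorphism
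$$\pi_1(X)/R\ra{\rm Aut}(A_n^r)=S_n\wr S_r=A_n^r\rtimes(\langle(12)\rangle\wr S_r).$$
Since $A_n^r$ has trivial centre, the inverse image of $\langle(12)\rangle\wr S_r$ is a complement to $A_n^r$ in $\pi_1(X)/R$. It is thus isomorphic to $\Gal_k$. The resulting homomorphism $\Gal_k\ra\langle(12)\rangle\wr S_r$ defines an \'etale algebra $k'$ of degree $r$ and an element $d\in k'^*$, up to squares, and
$$\pi_1(X)/R=\A_n^d(\bar k)\rtimes\Gal_k.$$
We obtain in this way a geometrically connected $\A_n^d$-torsor $Z\ra X$. Its twists are homogeneous spaces with geometric stabiliser $R$, and they have (BM) by induction. Condition (ii) holds by Proposition 3. Theorem 2 now shows that $X$ has (BM).

\medskip

{\it Proof of Theorem 3'.} Embed $G$ in $\SL_N(k)$ and put $X=\SL_N/G$. This variety has (BM), by Theorem 3 or, for $n=6$, by case 1) of Section 6. Lucchini Arteche $[13$, Cor.\ 6.3$]$ has shown that (BM) implies the surjectivity of
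$$H^1(k,G)\ra\prod_{v\in S}H^1(k_v,G)$$
whenever no finite place of $S$ divides $|G|$.

If $G$ is perfect with trivial Schur multiplier, then ${\rm Pic}(X_{\bar k})={\rm Hom}(G,\bar k^*)$ and $\Br(X_{\bar k})=H^2(G,\Q/\Z)$ both vanish. Hence $\Br(X)=\Br(k)$ and $X$ satisfies weak approximation. The map above is then surjective for every $S$ (see $[7,\ \S1]$).

Finally, for each conjugacy class of $G$, add to $S$ a finite place prime to $|G|$, and prescribe there an unramified homomorphism sending Frobenius into that class. The image of the global homomorphism then meets every conjugacy class, so it is equal to $G$.

\section{Other cases}

The same arguments apply to two families not covered by Theorem 3. In both, $G$ is a constant subgroup of $\SL_N$ over a number field, and $R$ is a normal subgroup of $G$.

\medskip

1) {\it Suppose that $G/R$ is $A_6$ or $S_6$, and that the composition factors of $R$ are cyclic of order different from $3$, or non-abelian alternating groups other than $A_6$. Then $\SL_N/G$ has {\rm (BM)}.}

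\medskip

The condition $n\neq6$ was used only to identify the automorphisms of $A_n$, and this is not needed here. We apply Theorem 2 directly to $Z=\SL_N/R$ and to the constant group $G/R$. Condition (i) holds by Theorem 3, and condition (ii) by Proposition 3.

\medskip

2) {\it Suppose that $G/R=S_n$ and that $R$ is solvable of odd order, possibly divisible by $3$. Then $\SL_N/G$ has {\rm (BM)}.}

\medskip

Here Theorem 1 is not needed. With $Z=\SL_N/R$, consider the map from the variety $X_1$ of Section 4 to the affine space of monic polynomials. The inertia has order $2$ along the discriminant, and is trivial along every other divisor. As $|R|$ is odd, the last two paragraphs of the proof of Lemma 4 remain valid with $\mu_2$ in place of $\mu_3$. So the generic fibre is split along every divisor. The fibres over rational points of $B$ have solvable stabilisers, and Lemma 1 applies.

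\medskip

{\sc Remark.-} Suppose that $G/R=S_n$ and that $|R|$ is divisible by $6$. Lemma 4 then applies neither to the ordinary space of polynomials, where the inertia has order $2$, nor to the family $P_{u,p}$, where it has order $3$. Both fibrations may have non-split fibres over a hypersurface of large degree. We do not treat this case.

\bigskip

{\sc References.-}

[1] E. Boughattas and D. Neftin, The Grunwald problem and homogeneous spaces with nonsolvable stabilisers, Ann. Inst. Fourier, to appear; arXiv:2404.09874.

[2] J.-L. Colliot-Th\'el\`ene and J.-J. Sansuc, Principal homogeneous spaces under flasque tori: applications, J. Algebra 106 (1987), 148--205.

[3] J. L. Demeio, Solvable descent and the Grunwald problem for solvable groups, preprint, arXiv:2604.18099 (2026).

[4] C. Demarche, G. Lucchini Arteche and D. Neftin, The Grunwald problem and approximation properties for homogeneous spaces, Ann. Inst. Fourier 67 (2017), 1009--1033.

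[5] T. Graber, J. Harris and J. Starr, Families of rationally connected varieties, J. Amer. Math. Soc. 16 (2003), 57--67.

[6] D. Harari, Fl\`eches de sp\'ecialisations en cohomologie \'etale et applications arithm\'etiques, Bull. Soc. Math. France 125 (1997), 143--166.

[7] D. Harari, Quelques propri\'et\'es d'approximation reli\'ees \`a la cohomologie galoisienne d'un groupe alg\'ebrique fini, Bull. Soc. Math. France 135 (2007), 549--564.

[8] Y. Harpaz and O. Wittenberg, On the fibration method for zero-cycles and rational points, Ann. of Math. 183 (2016), 229--295.

[9] Y. Harpaz and O. Wittenberg, Z\'ero-cycles sur les espaces homog\`enes et probl\`eme de Galois inverse, J. Amer. Math. Soc. 33 (2020), 775--805.

[10] Y. Harpaz and O. Wittenberg, Supersolvable descent for rational points, Algebra Number Theory 18 (2024), 787--814.

[11] A. S. Kondrat'ev, Normalizers of the Sylow $2$-subgroups in finite simple groups, Math. Notes 78 (2005), 338--346.

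[12] Nguyen Manh Linh, On the descent conjecture for rational points and zero-cycles, arXiv (2023).

[13] G. Lucchini Arteche, The unramified Brauer group of homogeneous spaces with finite stabilizer, Trans. Amer. Math. Soc. 372 (2019), 5393--5408.

[14] J.-F. Mestre, Extensions r\'eguli\`eres de $\Q(T)$ de groupe de Galois $\tilde A_n$, J. Algebra 131 (1990), 483--495.

[15] J.-F. Mestre, Correspondances compatibles avec une relation binaire, rel\`evement d'extensions de groupe de Galois ${\rm L}_3(2)$ et probl\`eme de Noether pour ${\rm L}_3(2)$, arXiv (February 2004).

[16] B. Plans, On Noether's problem for central extensions of symmetric and alternating groups, J. Algebra 321 (2009), 3704--3713.

[17] J.-J. Sansuc, Groupe de Brauer et arithm\'etique des groupes alg\'ebriques lin\'eaires sur un corps de nombres, J. reine angew. Math. 327 (1981), 12--80.

[18] F. Scavia, Y. Tschinkel and Z. Zhang, Noether's problem for alternating groups, preprint, arXiv:2612.15264 (2026).

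[19] A. Skorobogatov, Torsors and rational points, Cambridge University Press, 2001.

[20] G. Wilson, Collisions of Calogero--Moser particles and an adelic Grassmannian, Invent. Math. 133 (1998), 1--41.

[21] O. Wittenberg, Park City lecture notes: around the inverse Galois problem, arXiv:2302.13719.

\end{document}
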